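\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,text={15.5cm,25cm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Co{{\mathbb C}}
\def\B{{\mathbb B}}
\def\K{{\mathcal K}}
\def\Hi{{\mathcal H}}
\def\Hyp{{\mathcal R}}
\def\G{{\mathcal G}}
\def\As{{\mathfrak A}}
\def\F{{\mathfrak F}}
\def\KK{K\!K}
\def\id{\mathrm{id}}
\def\SO{\mathrm{SO}}
\def\cast{$C^{*}$}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\dist{dist}

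\begin{document}

\title{$K$-Theory without $K$-Homology for \cast-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable unital \cast-algebra with a tracial state, hence with nonzero rational $K$-theory, from which there is no nonzero morphism to any exact \cast-algebra, either in $\KK$-theory or in $E$-theory. The obstruction comes from finitely many relations and persists for ultraproducts of exact \cast-algebras. In particular, the universal coefficient theorem for $K$-homology fails in $E$-theory, even rationally and even approximately.
\end{abstract}

\keywords{$E$-theory, $\KK$-theory, universal coefficient theorem, exact \cast-algebras, property (T)}
\subjclass[2020]{Primary (19K35); Secondary (46L80, 46L85)}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

For topological spaces, homology and cohomology have the same acyclic objects, by the universal coefficient theorem (UCT). Rosenberg and Schochet proved the corresponding theorem for $K$-theory and $K$-homology on the bootstrap class of \cast-algebras (cf.\ \cite{RS}). If one inverts the $K$-equivalences, one obtains a homotopy category in which every \cast-algebra satisfies the UCT. In \cite{Uuye}, Uuye treated this category, Kasparov's $\KK$-theory and Connes-Higson's $E$-theory together, as homotopy categories of categories of fibrant objects. It is a basic problem to decide how much of the UCT survives in the last two.

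Skandalis showed that $K$-theory does not detect all objects of $\KK$-theory (cf.\ \cite{Sk}). We are concerned with the opposite question: can every $K$-theory class be detected by an index, that is, by a morphism to a well understood \cast-algebra? Recently Farah gave an example of a class of infinite order which pairs trivially with Kasparov's $K$-homology (cf.\ \cite[Section 4]{Farah}, where the question is attributed to Willett and unpublished examples are mentioned). His class is still detected by an extension by the compact operators, hence by $E$-theory. What fails there is the existence of a completely positive lifting.

In this paper we show that the answer is negative even if one allows asymptotic morphisms and arbitrary exact coefficients. We construct a separable unital \cast-algebra $\G$ with a tracial state such that
	\begin{equation}\label{eq main}
	\KK_*(A \otimes \G, B) = 0 \quad\text{and}\quad E_*(A \otimes \G, B) = 0
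	\end{equation}
for every separable $A$ and every separable exact $B$ (Theorem~\ref{thm main}). Here and below, $\otimes$ is the maximal tensor product. Because of the trace, the class of the unit has infinite order in $K_0(\G)$.

The algebra $\G$ is the infinite tensor power of a finitely presented algebra $G$. Let $\Gamma \subset \SO(5)$ be a finitely presented dense subgroup with property (T) and let $\sigma$ be its standard representation. Then $G$ is generated by a unitary representation $u$ of $\Gamma$ and the entries of a unitary equivalence
	\begin{equation}\label{eq intro relation}
	u^{\oplus 6} \cong (u \otimes \sigma) \oplus 1.
	\end{equation}
The geometric series $u = \sum_{n \ge 0} 6^{-n-1}\sigma^{\otimes n}$ solves this equation in a $\mathrm{II}_1$ factor. Over an exact algebra, roughly speaking, only finitely many irreducible representations of $\SO(5)$ can occur in $u$, and then there is no solution, even a virtual one.

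In Section~\ref{sec prelim}, we collect what we need about bivariant theories and about $\Gamma$. In Section~\ref{sec main}, we prove (\ref{eq main}), together with a version for ultraproducts. As corollaries, we get a simple example with a unique trace, and an obstruction to matrix approximation that depends only on the $E$-equivalence class of an algebra with its unit. We also prove a weaker statement for an arbitrary separable coefficient algebra. The one analytic estimate is in Appendix~\ref{app}.

Several of the ingredients have a history. The conflict between exactness and the finite-dimensional representations of a property (T) group goes back to Wassermann (cf.\ \cite{Was}; see also \cite{JP, Pisier}). Higson, Lafforgue and Skandalis used Kazhdan projections of this kind in $K$-theory (cf.\ \cite{HLS}). Ozawa recently proved that the hyperfinite $\mathrm{II}_1$ factor $\Hyp$ is not quasidiagonal, by showing that its tensor product with a suitable MF algebra is infinite (cf.\ \cite{Oz}). The idea of looking for an infinite projection in such a tensor product is his, and Corollary~\ref{cor MF} is a homotopy invariant strengthening of his conclusion. We also note the counterexample to Kirchberg's embedding problem in \cite{OAI}. These non-embedding results do not by themselves say anything about index pairings: the Cuntz algebra $\mathcal O_\infty$ has no MF quotient, yet it is $\KK$-equivalent to $\Co$.

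We do not settle the UCT problem for nuclear \cast-algebras. By (\ref{eq main}), our example is not even $E$-equivalent to an exact algebra.

\section{Bivariant Theories and Kazhdan Projections}\label{sec prelim}

\subsection{$\KK$-Theory and $E$-Theory}
Our references are \cite{BlaK, CH, GHT}.

\begin{notation} We write $\K$ for the compact operators, $\Omega A = C_0(\R) \otimes A$, and
	\[
	\As B = C_b([1,\infty), B)/C_0([1,\infty), B).
	\]
The functor $\As$ preserves short exact sequences. The minimal tensor product is denoted $\otimes_{\min}$, and Murray-von Neumann equivalence of projections is denoted $\sim$.
\end{notation}

A {\em Cuntz pair} from $A$ to $B$ is a pair of $*$-homomorphisms $\varphi_\pm\colon A \to M(B \otimes \K)$ whose difference takes values in $B \otimes \K$. For $A$ and $B$ separable, $\KK(A,B)$ is the set of homotopy classes of Cuntz pairs. For $A$ separable and $B$ arbitrary, $E(A,B)$ is the set of homotopy classes of asymptotic morphisms, i.e.\ of $*$-homomorphisms $\Omega A \to \As(\Omega B \otimes \K)$. Both are abelian groups under orthogonal sum, and $E(\Co, B) = K_0(B)$. If $T$ is either of the two theories, we put $T_*(A,B) = T(A,B) \oplus T(A, \Omega B)$.

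\begin{lem}\label{lem Milnor} Let $A = \varinjlim A_k$ be the limit of a sequence of separable \cast-algebras and let $B$ be separable. If $T = \KK$, assume that there are completely positive contractions $A \to A_k$ whose compositions with $A_k \to A$ converge pointwise to $\id_A$. If all the maps $T_*(A_{k+1}, B) \to T_*(A_k, B)$ are zero, then $T_*(A,B) = 0$.
\end{lem}
\begin{proof} Under these assumptions there is a Milnor sequence
	\[
	0 \to {\varprojlim}^1\, T_{*+1}(A_k, B) \to T_*(A,B) \to \varprojlim T_*(A_k,B) \to 0.
	\]
See \cite[Chapter 7]{GHT} for $E$-theory and \cite[Section 2.4]{MN} for $\KK$-theory. Both outer terms vanish.
\end{proof}

Now let $A$ be separable and let $I$ be any \cast-algebra. Suppose that $\Phi$ is either a Cuntz pair from $A \otimes I$ to a separable algebra $B$, or a $*$-homomorphism $\Omega A \otimes I \to \As(\Omega B \otimes \K)$ with $B$ arbitrary. For a projection $r \in M_k(I)$, the composition of $\Phi \otimes \id_{M_k}$ with $a \mapsto a \otimes r$ defines a class $[\Phi_r] \in T(A,B)$.

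\begin{lem}\label{lem swindle} Let $q, e \in I$ be projections with $q \oplus e \sim q \oplus 0$. Then $[\Phi_e] = 0$.
\end{lem}
\begin{proof} The class $[\Phi_r]$ is additive in $r$ and constant along norm continuous paths of projections. Equivalent projections are joined by such a path in a larger matrix algebra. Hence $[\Phi_q] + [\Phi_e] = [\Phi_q]$ in the group $T(A,B)$.
\end{proof}

\subsection{A Dense Subgroup of $\SO(5)$}

\begin{thm}[{Margulis \cite{Mar}, Sullivan \cite{Sul}}] The group $\SO(5)$ contains a dense subgroup $\Gamma$ which, as a discrete group, is finitely presented and has property (T). \qed
\end{thm}

For example, one can take the Galois conjugate of the cocompact lattice in $\SO(3,2)$ defined over $\Z[\sqrt2]$ by the form $x_1^2+x_2^2+x_3^2-\sqrt2(x_4^2+x_5^2)$ (cf.\ \cite[Section 6.4]{BHV}).

\begin{notation} We fix such a group $\Gamma$ and write $\sigma$ for the standard representation of $\SO(5)$ on $\Co^5$. We write $p \in C^*(\Gamma)$ for the {\em Kazhdan projection}, whose image in any unitary representation is the projection onto the invariant vectors.
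\end{notation}

The projection $p$ is the norm limit of the convolution powers of a lazy simple random walk. So for every $\varepsilon > 0$, there is a finitely supported probability measure $\mu$ on $\Gamma$ with
	\begin{equation}\label{eq mu}
	\Big\| p - \sum_{g} \mu(g)\, g \Big\|_{C^*(\Gamma)} \le \varepsilon.
	\end{equation}
By density, the irreducible representations of $\SO(5)$ stay irreducible and pairwise inequivalent on $\Gamma$. By Weyl's dimension formula, only finitely many of them have dimension below a given bound.

Although $\sigma$ has dimension $5$, tensoring with $\sigma$ can act as multiplication by $6$.

\begin{lem}\label{lem rho} There is a unitary representation $\rho$ of $\SO(5)$ such that
\begin{enumerate}
\item each irreducible representation occurs in $\rho$ with finite multiplicity,
\item the trivial representation occurs exactly once, and
\item $\sigma \otimes \rho \cong \rho^{\oplus 6}$.
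\end{enumerate}
\end{lem}
\begin{proof} Let $y > 0$ satisfy $y + y^{-1} = 3$. Then $y^k + y^{-k}$ is a positive integer for every $k$. For a finite-dimensional representation $V$ of $\SO(5)$, let $m_k$ be the multiplicity of the weight $k$ for the circle of rotations in the first two coordinates. Conjugation by $\mathrm{diag}(1,-1,1,1,-1)$ shows that $m_k = m_{-k}$. Thus
	\[
	d(V) = \sum_{k \in \Z} m_k y^k
	\]
is a nonnegative integer. The function $d$ is additive for direct sums and multiplicative for tensor products, with $d(1) = 1$ and $d(\sigma) = y + y^{-1} + 3 = 6$.

Put $\rho = \bigoplus_V V^{\oplus d(V)}$, where $V$ runs over the irreducible representations. Then (1) and (2) hold. Since $\sigma$ is self-dual, the multiplicity of an irreducible $W$ in $\sigma \otimes \rho$ is
	\[
	\sum_V d(V)\, [\sigma \otimes V : W] = \sum_V d(V)\,[\sigma \otimes W : V] = d(\sigma \otimes W) = 6\, d(W). \qedhere
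	\]
\end{proof}

\begin{notation}\label{notate pi} Let $\pi = 1_6 \otimes \rho$, acting on $\Hi = \Co^6 \otimes \Hi_\rho$. Let $\B$ be the algebra of bounded operators on $\Hi$.
\end{notation}

Exactness enters only through the following estimate, which is proved in Appendix~\ref{app}.

\begin{prop}\label{prop exact} Let $B$ be an exact \cast-algebra, let $\mu$ satisfy (\ref{eq mu}) and let $b_g \in B$ be contractions. Then, in $B \otimes_{\min} \B$,
	\begin{equation}
	\dist\Big( \sum_g \mu(g)\, b_g \otimes \pi(g),\ B \otimes \K(\Hi) \Big) \le \sqrt{\varepsilon}.
	\end{equation}
\end{prop}

Note that the elements $b_g$ are not required to satisfy any relations.

\section{A \cast-algebra without $K$-Homology}\label{sec main}

\subsection{The Algebra $G$}

\begin{defn} Let $G$ be the universal unital \cast-algebra generated by a unitary representation $(u_g)_{g \in \Gamma}$ and the entries of a unitary $v \in M_6(G)$, subject to
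	\begin{equation}\label{eq relation}
	v\,(u_g \otimes 1_6)\,v^* = (u_g \otimes \sigma(g)) \oplus 1, \qquad g \in \Gamma.
	\end{equation}
For a \cast-algebra $A$, we write $\iota\colon A \to A \otimes G$ for the map $a \mapsto a \otimes 1$.
\end{defn}

It is enough to impose (\ref{eq relation}) on generators of $\Gamma$. Hence $G$ is given by finitely many generators and finitely many $*$-polynomial relations.

\begin{prop}\label{prop trace} There is a unital $*$-homomorphism from $G$ to the hyperfinite $\mathrm{II}_1$ factor $\Hyp$. In particular, $G$ has a tracial state.
\end{prop}
\begin{proof} Let $\tau$ be the trace of $\Hyp$. Choose orthogonal projections $f_n \in \Hyp$, $n \ge 0$, with $\tau(f_n) = 5^n/6^{n+1}$. Their sum is $1$. Choose unital embeddings $j_n\colon M_5^{\otimes n} \to f_n \Hyp f_n$ and put
	\[
	U_g = \sum_{n \ge 0} j_n(\sigma(g)^{\otimes n}).
	\]
Define $*$-homomorphisms $\alpha_n, \alpha_n'\colon M_5^{\otimes n} \to M_6(\Hyp)$ by
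	\[
	\alpha_n(x) = j_n(x) \otimes 1_6, \qquad \alpha_0'(1) = 0 \oplus 1, \qquad \alpha'_{n+1} = (j_{n} \otimes \id_{M_5}) \oplus 0.
	\]
The projections $\alpha_n(1)$ are orthogonal with sum $1$, and so are the $\alpha_n'(1)$. Moreover,
	\[
	U_g \otimes 1_6 = \sum_n \alpha_n(\sigma(g)^{\otimes n}), \qquad (U_g \otimes \sigma(g)) \oplus 1 = \sum_n \alpha'_n(\sigma(g)^{\otimes n}).
	\]
Both $\alpha_n(1)$ and $\alpha_n'(1)$ have trace $(5/6)^n$ for $\tau \otimes \Tr$. Since $M_6(\Hyp)$ is a finite factor, there are partial isometries $v_n$ with $v_n^*v_n = \alpha_n(1)$ and $v_n \alpha_n(\cdot) v_n^* = \alpha_n'$. The unitary $\sum_n v_n$ and the representation $U$ satisfy (\ref{eq relation}).
\end{proof}

\subsection{An Infinite Projection}

\begin{defn} Let $q = (u \otimes \pi)(p) \in G \otimes \B$ and let $I \subseteq G \otimes \B$ be the closed ideal generated by $q$.
\end{defn}

If $\mu$ satisfies (\ref{eq mu}), then
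	\begin{equation}\label{eq q}
	\Big\| q - \sum_g \mu(g)\, u_g \otimes \pi(g) \Big\| \le \varepsilon.
	\end{equation}

\begin{lem}\label{lem infinite} There is a rank-one projection $e_0 \in \B$ such that $e = 1 \otimes e_0$ belongs to $I$ and $q \oplus e \sim q \oplus 0$ in $M_2(I)$.
\end{lem}
\begin{proof} Identify $G \otimes \B$ with $M_6(G) \otimes \B(\Hi_\rho)$. By (\ref{eq relation}), conjugation by $v \otimes 1$ carries the representation $u \otimes \pi$ to $(u \otimes \sigma \otimes \rho) \oplus (1 \otimes \rho)$, the blocks corresponding to $\Co^6 = \Co^5 \oplus \Co$. Evaluating at $p$, we get an orthogonal sum
	\[
	(v \otimes 1)\, q\, (v \otimes 1)^* = q' + 1 \otimes e_0,
	\]
where $q' = (u \otimes \sigma \otimes \rho)(p) \oplus 0$ and $e_0 = 0 \oplus \rho(p)$. By Lemma~\ref{lem rho}(2), $e_0$ has rank one. By Lemma~\ref{lem rho}(3), there is an isometry $w \in \B$ with range $\Co^5 \otimes \Hi_\rho$ which intertwines $\pi$ with $\sigma \otimes \rho$. Then $q' = (1 \otimes w)\,q\,(1 \otimes w)^* \sim q$. Finally, a partial isometry whose source projection lies in $I$ is itself in $I$.
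\end{proof}

\subsection{$\KK$-Theory}

\begin{thm}\label{thm KK} Let $A$ and $B$ be separable, with $B$ exact. Then the map
	\[
	\iota^*\colon \KK(A \otimes G, B) \to \KK(A, B)
	\]
is zero.
\end{thm}
\begin{proof} Let $\varphi_\pm$ be a Cuntz pair from $A \otimes G$ to $B$. Put $B' = B \otimes \K$, which is exact, and consider
	\[
	\Phi_\pm = \varphi_\pm \otimes \id \colon A \otimes G \otimes \B \to M(B') \otimes_{\min} \B \subseteq M(B' \otimes \K(\Hi)).
	\]
We claim that $\Delta = \Phi_+ - \Phi_-$ maps the ideal $A \otimes I$ into $B' \otimes \K(\Hi)$.

This ideal is the closed span of the elements $z = a \otimes (c \otimes x)\,q\,(c' \otimes x')$, where $a \in A$, $c, c' \in G$ and $x, x' \in \B$ are contractions. By (\ref{eq q}), $\Delta(z)$ is within $2\varepsilon$ of
	\[
	(1 \otimes x)\Big( \sum_g \mu(g)\, b_g \otimes \pi(g) \Big)(1 \otimes x'), \qquad b_g = (\varphi_+ - \varphi_-)(a \otimes c\,u_g c').
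	\]
The $b_g$ lie in $B'$ and have norm at most $2$. By Proposition~\ref{prop exact}, the distance from $\Delta(z)$ to $B' \otimes \K(\Hi)$ is at most $2\varepsilon + 2\sqrt\varepsilon$. As $\varepsilon$ is arbitrary, the claim follows.

Thus $\Phi = (\Phi_+, \Phi_-)$ restricts to a Cuntz pair from $A \otimes I$ to $B$. By Lemmas~\ref{lem swindle} and \ref{lem infinite}, $[\Phi_e] = 0$. But $\Phi_e$ is the pair $a \mapsto \varphi_\pm(a \otimes 1) \otimes e_0$, which represents $\iota^*[\varphi_+, \varphi_-]$.
\end{proof}

\subsection{$E$-Theory}

Here we can allow much larger coefficient algebras.

\begin{notation}\label{notate reduced} Let $(B_n)$ be a sequence of \cast-algebras and let $\F$ be a filter on $\N$. The {\em reduced product} $\prod_\F B_n$ is the quotient of $\prod_n B_n$ by the sequences that tend to zero along $\F$. We write
	\[
	\kappa\colon \prod\nolimits_\F B_n \to \prod\nolimits_\F (B_n \otimes \K(\Hi)), \qquad (b_n) \mapsto (b_n \otimes e_0).
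	\]
This covers ultraproducts and the algebras $\prod B_n/\bigoplus B_n$. A principal ultrafilter gives a single algebra $B$, and then $\kappa$ induces an isomorphism in $E$-theory.
\end{notation}

\begin{thm}\label{thm E} Let $A$ be separable and let $B = \prod_\F B_n$, with each $B_n$ exact. Then $\kappa_*\iota^*\beta = 0$ for every $\beta \in E(A \otimes G, B)$. In particular, if $B$ is exact, then the map
	\[
	\iota^*\colon E(A \otimes G, B) \to E(A,B)
	\]
is zero.
\end{thm}
\begin{proof} Put $D = C_0(\R) \otimes \K$ and
	\[
	L = \prod\nolimits_\F (B_n \otimes_{\min} \B), \qquad J = \prod\nolimits_\F (B_n \otimes \K(\Hi)).
	\]
Then $J$ is an ideal of $L$. The formula $(b_n) \otimes x \mapsto (b_n \otimes x)$, tensored with $\id_D$, defines a $*$-homomorphism $\theta\colon D \otimes B \otimes \B \to D \otimes L$.

First we check that, for contractions $b_g \in D \otimes B$ and $\mu$ as in (\ref{eq mu}),
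	\begin{equation}\label{eq reduced estimate}
	\dist\Big( \sum_g \mu(g)\, \theta(b_g \otimes \pi(g)),\ D \otimes J \Big) \le \sqrt\varepsilon.
	\end{equation}
The norm of an element of $D \otimes (L/J)$ is the supremum of the norms of the finite matrix corners of its values at the points of $\R$. So we may replace $D$ by $M_k$. Then each $b_g$ lifts to a sequence of contractions in the exact algebras $M_k(B_n)$, and Proposition~\ref{prop exact} applies in each coordinate $n$. This proves (\ref{eq reduced estimate}).

Now represent $\beta$ by $\varphi\colon \Omega A \otimes G \to \As(D \otimes B)$. For $z \in \Omega A \otimes G$, choose a representative $t \mapsto \varphi_t(z)$ of $\varphi(z)$ which is bounded by $\|z\|$. The formula
	\[
	\Phi(z \otimes x) = \big[\, t \mapsto \theta(\varphi_t(z) \otimes x) \,\big]
	\]
does not depend on this choice and defines a $*$-homomorphism on the algebraic tensor product with $\B$. Hence it extends to
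	\[
	\Phi\colon \Omega A \otimes G \otimes \B \to \As(D \otimes L).
	\]
Let $a \in \Omega A$ be a contraction. Apply (\ref{eq reduced estimate}) to $b_g = \varphi_t(a \otimes u_g)$ for each $t$. Together with (\ref{eq q}), this shows that the image of $\Phi(a \otimes q)$ in $\As(D \otimes (L/J))$ has norm at most $\varepsilon + \sqrt\varepsilon$. Therefore $\Phi(a \otimes q)$ lies in the ideal $\As(D \otimes J)$. The elements $a \otimes q$ generate the ideal $\Omega A \otimes I$, so $\Phi$ restricts to a $*$-homomorphism
	\[
	\Omega A \otimes I \to \As(D \otimes J) = \As(\Omega J \otimes \K).
	\]
By Lemmas~\ref{lem swindle} and \ref{lem infinite}, $[\Phi_e] = 0$ in $E(A,J)$. By construction, $[\Phi_e] = \kappa_*\iota^*\beta$.
\end{proof}

\subsection{The Universal Coefficient Theorem}

\begin{defn} Let $\G$ be the inductive limit of the algebras $G^{\otimes k}$ along the maps $\iota$.
\end{defn}

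\begin{thm}\label{thm main} The algebra $\G$ is separable and unital and has a tracial state, so that $[1] \in K_0(\G)$ has infinite order. For every separable $A$ and every separable exact $B$,
	\[
	\KK_*(A \otimes \G, B) = 0 \quad\text{and}\quad E_*(A \otimes \G, B) = 0.
	\]
\end{thm}
\begin{proof} The infinite product of copies of the trace of Proposition~\ref{prop trace} is a tracial state on $\G$. The algebra $A \otimes \G$ is the inductive limit of the algebras $A_k = A \otimes G^{\otimes k}$, and $A_{k+1} = A_k \otimes G$. Applying the trace to all the factors after the $k$-th gives the completely positive contractions required in Lemma~\ref{lem Milnor}. By Theorems~\ref{thm KK} and \ref{thm E}, applied to $B$ and $\Omega B$, the maps $T_*(A_{k+1},B) \to T_*(A_k,B)$ are zero in both theories. Now use Lemma~\ref{lem Milnor}.
\end{proof}

\begin{cor} Let $B$ be either $\Co$ or the universal UHF algebra, and let $T$ be $\KK$ or $E$. Then there is no exact sequence
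	\[
	0 \to \Ext(K_{*+1}(\G), K_*(B)) \to T_*(\G, B) \to \Hom(K_*(\G), K_*(B)) \to 0.
	\]
\end{cor}
\begin{proof} The middle term is zero. On the other hand, $\Hom(K_0(\G), \Q) \neq 0$. Also $\Hom(K_0(\G), \Z)$ and $\Ext(K_0(\G), \Z)$ cannot both vanish, since this happens only for the zero group.
\end{proof}

\begin{rem}
\begin{enumerate}
\item In the language of \cite{Uuye}, the map $0 \to \G$ is not a $K$-equivalence, although it is inverted by all the cohomology theories $T_*(-,B)$ with $B$ separable and exact.
\item The same holds for the map $F \to \Co$, where $F$ is the homotopy fibre of the unit $\Co \to \G$. Thus $F$ has the $K$-homology of a point with all such coefficients. However, $K_0(F) \to K_0(\Co)$ is zero, because $K_0(\Co) \to K_0(\G)$ is injective.
\item The vanishing extends to all $B$ in the thick subcategory generated by the separable exact algebras. As $\G$ is nonzero in both theories, it does not belong to this subcategory.
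\end{enumerate}
\end{rem}

In $E$-theory, there is an example whose $K$-theory and traces are those of a simple AF algebra.

\begin{cor}\label{cor simple} There is a separable simple unital \cast-subalgebra $S \subset \Hyp$ with a unique tracial state such that $K_1(S) = 0$, the trace embeds $K_0(S)$ in $\R$, and $E_*(A \otimes S, B) = 0$ for every separable $A$ and every separable exact $B$.
\end{cor}
\begin{proof} Call a separable unital \cast-subalgebra of a $\mathrm{II}_1$ factor {\em good} if it is simple, has a unique tracial state and trivial $K_1$, and the trace is injective on $K_0$. The factor itself has these four properties, so by the usual closing-off argument every separable subalgebra is contained in a good one (cf.\ \cite[II.8.5]{BlaOA}). The closure of an increasing union of a sequence of good subalgebras is good.

Write $\Hyp$ as an infinite von Neumann tensor power of itself. Using Proposition~\ref{prop trace}, choose good subalgebras $S_k$ of the product of the first $k$ factors, such that $S_{k+1}$ contains $S_k$ and an image of $G$ in the $(k+1)$-st factor. Let $S$ be the closure of their union. The inclusion $S_k \to S_{k+1}$ factors through $\iota\colon S_k \to S_k \otimes G$, so Theorem~\ref{thm E} and Lemma~\ref{lem Milnor} apply to $A \otimes S = \varinjlim A \otimes S_k$.
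\end{proof}

\subsection{Approximate Representations}

Recall that a separable \cast-algebra is {\em MF} if it embeds in some $\prod M_{k_n}/\bigoplus M_{k_n}$ (cf.\ \cite{BK}).

\begin{cor}\label{cor MF} Let $C$ be a separable unital \cast-algebra and suppose that some $\alpha \in E(G, C)$ satisfies $\alpha_*[1] = [1]$. If there is a unital $*$-homomorphism $C \to \prod_\F B_n$, with each $B_n$ unital and exact, then
	\[
	\{ n \in \N \mid [1] = 0 \text{ in } K_0(B_n) \} \in \F.
	\]
In particular, $C$ has no nonzero MF quotient, and no unital $*$-homomorphism to an ultrapower of $\mathcal O_m$ for $3 \le m \le \infty$.
\end{cor}
\begin{proof} Apply Theorem~\ref{thm E}, with $A = \Co$, to the composition of $\alpha$ with the given $*$-homomorphism. We get $[\kappa(1)] = 0$ in $K_0(\prod_\F (B_n \otimes \K(\Hi)))$. This reduced product is the inductive limit, over $X \in \F$, of the products indexed by $X$. By continuity of $K_0$, the class of $(1 \otimes e_0)_{n \in X}$ vanishes for some $X \in \F$. Now evaluate at $n \in X$.
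\end{proof}

The hypothesis holds for $G$ and $\G$, and for the algebra $S$ of Corollary~\ref{cor simple}. It is preserved by $E$-equivalences that respect the class of the unit. Taking $C = G$, we get a finite statement.

\begin{cor} Fix a finite presentation of $G$ by contractions. There is $\delta > 0$ such that $[1] = 0$ in $K_0(B)$ whenever a unital exact \cast-algebra $B$ contains contractions satisfying the relations up to $\delta$.
\end{cor}
\begin{proof} Otherwise, counterexamples $B_n$ for $\delta = 1/n$ give a unital $*$-homomorphism $G \to \prod B_n/\bigoplus B_n$, contradicting Corollary~\ref{cor MF}.
\end{proof}

\begin{cor} Let $N$ be a $\mathrm{II}_1$ factor and let $B = \prod_\F B_n$, with each $B_n$ exact. For every $*$-homomorphism $\varphi\colon \Omega N \to \As(\Omega B \otimes \K)$, the map $\kappa_*\varphi_*$ vanishes on $K_0(N) = \R$.
\end{cor}
\begin{proof} If $f \in N$ is a nonzero projection, then $fNf$ contains $\Hyp$ unitally. So there is a $*$-homomorphism $G \to N$ sending $1$ to $f$, and $\kappa_*\varphi_*[f] = 0$ by Theorem~\ref{thm E}. The classes $[f]$ generate $K_0(N)$.
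\end{proof}

\subsection{Arbitrary Coefficients}

No single algebra can serve for all separable $B$, as its identity morphism shows. However, a weaker result holds if the algebra may depend on $B$.

\begin{prop} For every separable \cast-algebra $B$, there is a separable unital \cast-subalgebra $S \subset \Hyp$ such that $\beta_*[1] \in K_0(B)$ is torsion for all $\beta \in E(S,B)$.
\end{prop}
\begin{proof} Let $V$ run over the irreducible representations of $\SO(5)$, all of which are self-dual. Let $P \subset \prod_V \End(V)$ be the \cast-algebra generated by $\Gamma$. The image of $p$ under the diagonal representation defines a class $x \in K_0(C^*(\Gamma) \otimes P)$. Evaluating at $V$ gives classes $x_V \in K_0(C^*(\Gamma))$.

For $\gamma \in E(C^*(\Gamma), B)$, the family $(\gamma_* x_V)_V$ is determined by $(\gamma \otimes \id_P)_*x$, an element of the countable group $K_0(B \otimes P)$. So only countably many such families occur. On the other hand, there are uncountably many families $(c_V)$ of positive rational numbers with $\sum_V c_V \dim V = 1$. Since $K_0(B) \otimes \Q$ is countable, we can choose one such that $(c_V z)_V$ is not of the form $(\gamma_*x_V)_V$ for any nonzero $z \in K_0(B) \otimes \Q$.

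Let $\psi\colon C^*(\Gamma) \to \Hyp$ be the sum of the representations $V$, placed in orthogonal corners of trace $c_V \dim V$. Then $\psi_*x_V$ has trace $c_V$. Let $S$ be a good subalgebra containing the image of $\psi$, in the sense of the proof of Corollary~\ref{cor simple}. In $K_0(S) \otimes \Q$ we have $\psi_*x_V = c_V[1]$. Hence $(\psi^*\beta)_*x_V = c_V\,\beta_*[1]$ in $K_0(B) \otimes \Q$ for all $V$, which forces $\beta_*[1] = 0$ there.
\end{proof}

\appendix
\section{The Estimate for Exact Algebras\\ (following Wassermann and Pisier)}\label{app}

Estimates of the following kind are known; see \cite{Was, JP, Pisier} and, for a close variant, \cite[Claim 5.1]{Farah}. We include a proof of the form that we use.

\begin{lem}\label{lem matrix} Let $V$ be an irreducible unitary representation of $\Gamma$ of finite dimension $N$, let $\mu$ satisfy (\ref{eq mu}) and let $a_g \in M_d$ be contractions. Then
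	\begin{equation}
	\Big\| \sum_g \mu(g)\, a_g \otimes V(g) \Big\| \le \sqrt{\varepsilon + d/N}.
	\end{equation}
\end{lem}
\begin{proof} Identify $\Co^d \otimes \Co^N$ with the $d \times N$ matrices, with the Hilbert-Schmidt norm. Then $a_g \otimes V(g)$ acts by $X \mapsto a_g X w_g^*$, where $w$ is the conjugate representation of $V$. Let $X$ and $Y$ be unit vectors. Their polar decompositions can be written
	\[
	X = |X^*|^{1/2}\, s\, |X|^{1/2}, \qquad Y = |Y^*|^{1/2}\, r\, |Y|^{1/2},
	\]
with partial isometries $s$ and $r$. Thus
	\[
	\Tr(Y^* a_g X w_g^*) = \Tr\Big( \big(r^*|Y^*|^{1/2} a_g |X^*|^{1/2} s\big)\,\big(|X|^{1/2} w_g^* |Y|^{1/2}\big) \Big).
	\]
By H\"older's inequality, the first factor has Hilbert-Schmidt norm at most $1$. The square of the Hilbert-Schmidt norm of the second is $\Tr(w_g|X|w_g^*|Y|)$. Applying the Cauchy-Schwarz inequality to the trace and then to $\mu$, we get
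	\begin{equation}\label{eq CS}
	\Big| \sum_g \mu(g) \Tr(Y^* a_g X w_g^*) \Big|^2 \le \sum_g \mu(g) \Tr(w_g|X|w_g^*|Y|).
	\end{equation}
Conjugation by $w$ is a unitary representation of $\Gamma$ on $M_N$. By Schur's lemma, $p$ acts in it as the projection onto the scalars. Hence, by (\ref{eq mu}), the right-hand side of (\ref{eq CS}) is at most $\varepsilon + \Tr|X|\Tr|Y|/N$. Finally, $X$ and $Y$ have rank at most $d$, so $\Tr|X|$ and $\Tr|Y|$ are at most $\sqrt d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop exact}] Write $\pi = \bigoplus_k V_k$ with $V_k$ irreducible. By Lemma~\ref{lem rho}(1), $\dim V_k \to \infty$. The element $\sum_g \mu(g)\, b_g \otimes \pi(g)$ is block diagonal, and each of its blocks lies in $B \otimes \K(\Hi)$. So it suffices to show that
	\begin{equation}\label{eq limsup}
	\limsup_{k \to \infty} \Big\| \sum_g \mu(g)\, b_g \otimes V_k(g) \Big\| \le \sqrt\varepsilon.
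	\end{equation}
Represent $B$ faithfully on a Hilbert space $\Hi'$ and let $\delta > 0$. Since $B$ is exact, there are completely positive contractions $\alpha\colon B \to M_d$ and $\beta\colon M_d \to \B(\Hi')$ with $\|\beta\alpha(b_g) - b_g\| \le \delta$ on the support of $\mu$ (cf.\ \cite[Theorem 3.9.1]{BO}). By Lemma~\ref{lem matrix},
	\[
	\Big\| \sum_g \mu(g)\, b_g \otimes V_k(g) \Big\| \le \delta + \Big\| \sum_g \mu(g)\, \alpha(b_g) \otimes V_k(g) \Big\| \le \delta + \sqrt{\varepsilon + d/\dim V_k}.
	\]
Letting $k \to \infty$ and then $\delta \to 0$ gives (\ref{eq limsup}).
\end{proof}

\end{document}
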